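\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem*{Main}{Main Theorem}
\newtheorem*{Cornonumb}{Corollary}
\theoremstyle{remark}
\newtheorem*{Rem}{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\cp}{\mathbb CP^2}
\newcommand{\cpb}{\overline{\mathbb CP^2}}
\newcommand{\s}{\mathfrak s}
\newcommand{\SW}{\mathit{SW}}

\begin{document}

\title{Simply connected 4-manifolds without smooth involutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct closed, simply connected, smooth 4-manifolds which admit no
diffeomorphism of order $2$, and which are therefore not 2-fold branched covers
of any manifold. They also admit no diffeomorphism of order $3$, $5$ or $7$. The
examples are minimal and symplectic, and they occur in infinite families, each
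homeomorphic to a single connected sum of copies of $\cp$ and $\cpb$.
\end{abstract}

\maketitle
\setcounter{section}{-1}

\section{Introduction}

Many familiar simply connected 4-manifolds are built as branched covers, and so
come with periodic diffeomorphisms. Whether some symmetry must always be present
is an old question; see \cite{E2} for dimension four and \cite{P} for higher
dimensions. In the topological category much is known. Edmonds \cite{E1} showed
that every closed simply connected 4-manifold has a locally linear action of
$\Z/p$ for every odd prime $p$. Kwasik and Vogel \cite{KV} found simply
connected 4-manifolds with no locally linear involution, but their obstruction
is the Kirby--Siebenmann invariant, so their examples cannot be smoothed.

Gauge theory rules out many particular smooth actions. Ruberman \cite{R} treats
homologically trivial involutions of spin manifolds. Liu and Nakamura \cite{LN}
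use a vanishing theorem of Fang \cite{F} to exclude certain actions of order $3$
on the K3 surface. Closest to the present paper is the work of Chen and Kwasik
\cite{CK}, who use knot surgery on three tori to produce exotic K3 surfaces
whose finite symmetry groups are severely restricted. None of these results
excludes all involutions, and to our knowledge it has remained open whether
every closed simply connected smooth 4-manifold admits one. We show that the
answer is no.

\begin{Main}
Let $g>10^5$ be odd. There are infinitely many pairwise nondiffeomorphic minimal
symplectic 4-manifolds homeomorphic to
$$(2g^2+3)\,\cp\ \#\ (2g^2+16g+11)\,\cpb,$$
none of which admits a diffeomorphism of order $2$, $3$, $5$ or $7$.
\end{Main}

No assumption is made on the fixed set or on the action in homology. The
standard smooth structure on the same manifold carries a circle action. Since a
compact Lie group of positive dimension contains an involution, we obtain the
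following.

\begin{Cornonumb}
There is a closed simply connected smooth 4-manifold on which every Riemannian
metric has a finite isometry group of order prime to $210$. It is not a smooth
2-fold branched cover of any manifold, nor a regular branched cover of any
degree between $2$ and $10$.
\end{Cornonumb}

Sections 1 and 2 collect what we need about Seiberg--Witten invariants and
cyclic actions. In Section 3 we build the manifolds and show that a periodic map
either fixes all the basic classes or reverses them all. The use of knot surgery
for this purpose follows \cite{CK}, and the use of homology orientations goes
back to Donaldson \cite{D}. The two alternatives are excluded in Sections 4
and~5.

The main new point is in Section 5. The basic classes of our manifolds vary over
an isotropic lattice of almost half the rank of $H_2$. This forces the
contributions of the isolated fixed points to the equivariant index to be nearly
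uncorrelated as the basic class varies. For some basic class they almost cancel,
and this contradicts Fang's theorem. We do not exclude actions of prime order
$p\geq 11$; the obstacle is explained in Section~6.

\section{Seiberg--Witten Invariants}

Let $M$ be a closed oriented smooth 4-manifold with $b^+>1$ and with $H_1(M)$
torsion free. We identify $H^2(M)$ with $H_2(M)$, and a line bundle with its
first Chern class. The Seiberg--Witten invariants \cite{M} form an element
$$\SW_M=\sum_{\s}\SW(\s)\,e^{c_1(\s)}\in\Z[H_2(M)],$$
and the classes with nonzero coefficient are the {\em basic classes}. The
overall sign depends on a homology orientation. Thus if $b_1(M)=0$ and $\tau$ is
an orientation preserving isometry of some metric on $M$, then
\begin{equation}\label{nat}
\tau_*\SW_M=\det(\tau|H^+)\,\SW_M ,
\end{equation}
where $H^\pm$ are the spaces of self-dual and anti-self-dual harmonic forms.

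If $M$ is symplectic, then it has simple type \cite{T1}. For every basic class
$c$ and every closed connected oriented surface $F\subset M$ of genus
$h\geq0$, we then have
\begin{equation}\label{adj}
|c\cdot F|+F^2\leq 2h .
\end{equation}
This is the adjunction inequality of \cite{KM,MST,OS}, applied after adding a
trivial handle to $F$.

{\bf Surgery on tori.}
Let $T\subset M$ be a torus of square zero which is nonzero in $H_2(M;\R)$. The
fiber sum $M\#_TE(n)$ replaces $\nu T$ with the complement of a regular fiber in
the elliptic surface $E(n)$. That complement is simply connected. For a knot
$C\subset S^3$, the knot surgery $M_C$ replaces $\nu T$ with
$S^1\times(S^3-\nu C)$, the longitude of $C$ being glued to the meridian of $T$.
Collapsing the knot exterior to a solid torus identifies $H_2(M_C)$ with
$H_2(M)$ as lattices. We use the following cases of Taubes's gluing theorem
\cite{T2}. Part (b) is due to Fintushel and Stern \cite{FS}, under additional
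hypotheses which \cite{T2} removes.

\begin{Thm}\label{glue}
\begin{itemize}
\item[(a)] Suppose that $H^1(M)\to H^1(T)$ is onto, so that
$H_2(M-\nu T)\to H_2(M)$ is injective. Then $\SW_M\,(e^T-e^{-T})^n$ lies in
$\Z[H_2(M-\nu T)]$, and its image in $\Z[H_2(M\#_TE(n))]$ is
$\pm\SW_{M\#_TE(n)}$.
\item[(b)] $\SW_{M_C}=\pm\SW_M\,\Delta_C(e^{2T})$, where $\Delta_C$ is the
symmetrized Alexander polynomial.
\end{itemize}
\end{Thm}

\section{Cyclic Actions}

In this section $X$ is a closed simply connected smooth 4-manifold, $p$ is a
prime, and $G=\langle\tau\rangle\cong\Z/p$ acts nontrivially on $X$, preserving
the orientation and a metric. The fixed set consists of isolated points and
surfaces. Fix a nontrivial character $\zeta:G\to S^1$.

\begin{Lem}\label{lift}
The action lifts to every line bundle, and to every spin$^c$ structure, whose
first Chern class is invariant. If there is such a spin$^c$ structure, then
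every fixed surface is orientable.
\end{Lem}

\begin{proof}
Let $\tilde\tau$ be any unitary lift of $\tau$. Then $\tilde\tau^p$ is
multiplication by an invariant function $X\to S^1$. Write this function as
$e^{if}$. The difference $f\circ\tau-f$ is constant and has mean zero, so $f$ is
invariant. Hence $(e^{-if/p}\tilde\tau)^p=1$.

For odd $p$ the rotation orients the normal bundle of a fixed surface $F$. For
$p=2$, the lift acts on $S^+|_F$ with eigenvalues $1$ and $-1$, since it induces
a nontrivial rotation of $\Lambda^+$. So $i\tilde\tau$ is Clifford
multiplication by a nowhere zero invariant self-dual form along $F$. Such a form
orients $F$.
\end{proof}

Let $\s$ be an equivariant spin$^c$ structure, let $c=c_1(\s)$, and let
$\chi_\s$ be the character of the index of its Dirac operator. Near a component
of the fixed set, $X$ has an invariant almost complex structure, and $\s$ is the
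canonical structure twisted by an equivariant line bundle. The fixed point
formula \cite{AS} therefore takes its holomorphic form. On $G-\{1\}$,
\begin{equation}\label{index}
\chi_\s=\sum_x\nu_x+\sum_F\nu_F,
\end{equation}
where $x$ runs over the isolated fixed points, $F$ over the fixed surfaces, and
$$\nu_x=\frac{\zeta^{e_x}}{(1-\zeta^{\alpha_x})(1-\zeta^{\beta_x})},\qquad
\nu_F=z^{e_F}\left(\frac{c\cdot F}{2(1-z)}-\frac{(1+z)F^2}{2(1-z)^2}\right),
\quad z=\zeta^{\alpha_F}.$$
The rotation numbers $\alpha_x,\beta_x,\alpha_F\in\Z/p$ are nonzero. An
equivariant line bundle $L$ has a weight $w_x(L)$ or $w_F(L)$ in $\Z/p$ on each
fixed component. Twisting $\s$ by $L$ replaces $c$ with $c+2L$, and multiplies
each term by the corresponding $\zeta^{w(L)}$.

\begin{Lem}\label{sum}
For each fixed surface $F$ and each character $\rho:G\to S^1$, there is a number
$t\in\{-\frac{p-1}2,-\frac{p-3}2,\ldots,\frac{p-1}2\}$ such that
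$$\sum_{\gamma\neq1}\overline{\rho(\gamma)}\,\nu_F(\gamma)
=\frac12\bigl(t\,c\cdot F+t^2F^2\bigr)-\frac{p^2-1}{24}\,F^2 .$$
\end{Lem}

\begin{proof}
The sum is $\frac12(c\cdot F)A(w)-\frac12F^2B(w)$ for some $1\leq w\leq p$,
where
$$A(w)=\sum_z\frac{z^w}{1-z},\qquad B(w)=\sum_z\frac{z^w(1+z)}{(1-z)^2},$$
and $z$ runs over the nontrivial $p$th roots of unity. Both $A$ and $B$ have
mean zero in $w$. For $1\leq w<p$ we have $A(w+1)-A(w)=1$ and
$B(w)-B(w+1)=A(w)+A(w+1)$. Setting $t=w-\frac{p+1}2$, we get $A(w)=t$ and
$B(w)=\frac{p^2-1}{12}-t^2$.
\end{proof}

\begin{Thm}[Fang \cite{F}; see also \cite{N}]\label{fang}
Suppose that $b^+\geq2$ and that $G$ acts trivially on $H^+$. Let $\s$ be an
equivariant spin$^c$ structure. If every irreducible character of $G$ has
multiplicity at most $(b^+-1)/2$ in $\chi_\s$, then $\SW(\s)\equiv0\pmod p$.
\end{Thm}

\section{The Manifolds}

Fix an odd integer $g>10^5$, and set
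$$k=g^2+2,\qquad \ell=2g^2+2,\qquad r=16g+9 .$$

{\bf Tori in a product.}
Let $\Sigma$ be the double of a planar surface $P$ with boundary curves
$a_1,\ldots,a_g,a_*$, oriented so that $[a_*]=\sum[a_i]$. Let $b_i$ be the
double of an arc from $a_i$ to $a_*$, these arcs being disjoint. Choose disjoint
regular neighborhoods $H_i$ of $a_i\cup b_i$, and simple closed curves
$c_i\subset H_i$ in the classes $[a_i]+[b_i]$. In each $H_i$ take three parallel
copies of $a_i$, missing $a_*$. We call the one nearest to the interior of $P$
the {\em first copy}.

For $i,j\in\Z/g$, the {\em block} $(i,j)$ consists of three tori in
$H_i\times H_j$:
$$\begin{array}{llll}
a_i\times a_j,&a_i\times b_j,&a_i\times c_j&\text{if }j\neq i+1,\\
a_i\times a_j,&b_i\times a_j,&c_i\times a_j&\text{if }j=i+1.
\end{array}$$
In the upper row we use the three copies of $a_i$, and in the lower row the
three copies of $a_j$. In both rows the middle torus uses the first copy. We add
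one more torus, $T_*=a_*\times a_*$. All of these tori are disjoint and
Lagrangian for a product form. The classes of a block span a lattice of rank
two, and any two of them are a basis for it.

Following Gompf \cite{G}, we kill the fundamental group by fiber sums. Call the
$2g$ tori $a_i\times b_i$ and $b_i\times a_{i+1}$ the {\em summed tori}, and put
$T_0=a_1\times b_1$. Let $Y$ be obtained from $\Sigma\times\Sigma$ by summing
with $E(2)$ along $T_0$, and with $E(1)$ along each of the other summed tori.

The decomposition of $E(2)$ as a fiber sum of two copies of $E(1)$ writes its
fiber complement as $U_0\cup(T^3\times[0,1])\cup U_1$. Here $U_0$ and $U_1$ are
the complements of one and of two fibers in $E(1)$. At three successive levels
of the collar, choose linear tori $R_1,R_2,R_3$. We take $R_1$ and $R_2$ to be
the two rim tori (compare \cite{GM}), and $R_3$ to have class $T_0+R_1+R_2$.

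The {\em knotted tori} are $R_1,R_2,R_3,T_*$ and all the tori in the blocks
which are not summed. To each knotted torus $T$ we assign a prime $m_T$, to be
chosen below. Let $C_T$ be the $(m_T,1)$-cable of the $(2,7)$ torus knot. It is
fibered, and
$$\Delta_{C_T}(u)=\pm\sum_{n=-3}^3(-1)^nu^{nm_T}.$$
Let $X$ be the result of knot surgery on $Y$ along every knotted torus $T$,
using $C_T$. We glue the meridian of $C_T$ to a push-off of a circle on $T$. For
$T_*$ and for tori in the upper row, this is a product push-off of the first
factor. For tori in the lower row, it is a product push-off of the second
factor. For $R_q$ it is a linear circle, pushed in the collar towards $U_0$.

\begin{Prop}\label{top}
The manifold $X$ is simply connected and symplectic, with
$b^+=\ell+1=2k-1$ and $b^-=\ell+r$.
\end{Prop}

\begin{proof}
A knot group is normally generated by its meridian. So if the chosen push-off on
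a knotted torus $T$ is nullhomotopic, then the group of $C_T$ dies, and with it
the meridian of $T$.

Apply this first inside the fiber complement of $E(2)$. The push-off on $R_q$
can be moved into the simply connected piece $U_0$, crossing only the earlier
tori. By induction, the three knot groups and the three meridians die. Hence
this piece is still simply connected after the surgeries. It follows that every
loop on the boundary of a neighborhood of a summed torus is trivial in $X$.

Let $Z\subset X$ be the complement in $\Sigma\times\Sigma$ of neighborhoods of
all the product tori. Choose $o$ in the interior of $P$, outside every $H_i$.
Each of our curves in $H_i$ can be joined to $o$ by an arc which misses $a_*$
and the other $H_j$. For the first copy of $a_i$, the arc can also miss the
other two copies. The curve $a_*$ can be joined to $o$ by an arc missing every
$H_i$. The product of such an arc with a curve in the other factor is an
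annulus. These annuli lie in $Z$ in the following cases, and they carry into
$(\Sigma\times o)\cup(o\times\Sigma)$
\begin{itemize}
\item[(1)] push-offs of both factors of each summed torus; and
\item[(2)] the chosen push-off on each knotted product torus.
\end{itemize}
Indeed, an annulus belonging to a block misses $T_*$ and the other blocks, and
it misses the other two tori of its own block because it avoids their copies of
the $a$-curve. The annulus for $T_*$ misses every block.

By (1), all loops in $\Sigma\times o$ and in $o\times\Sigma$ are trivial in $X$.
By (2), the remaining knot groups and meridians then die. Thus
$\pi_1(Z)\to\pi_1(X)$ is onto, and it factors through
$\pi_1(\Sigma\times\Sigma)$, whose generators have trivial image. So
$\pi_1(X)=1$.

Disjoint homologically essential Lagrangian tori become symplectic after a small
perturbation of the form \cite{G}. This applies to the product tori, and then to
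$R_1$ and $R_2$; the torus $R_3$ is symplectic already. Fiber sums along
symplectic tori, and knot surgeries on them with fibered knots, are symplectic
operations \cite{G,FS}. Finally, $e(X)=4(g-1)^2+12(2g+1)$ and
$\sigma(X)=-8(2g+1)$, which gives $b^\pm$.
\end{proof}

{\bf The basic classes.}
The factors of the summed tori form a basis of $H_1(\Sigma\times\Sigma)$.
Therefore Theorem~\ref{glue}(a) applies to each fiber sum in turn, and the
linear relations among the product tori persist in $H_2(Y)=H_2(X)$. Let
$\Lambda\subset H_2(X)$ be the lattice spanned by all the summed and knotted
tori. It is isotropic. It is generated by the set $\mathcal B$ consisting of
$R_1$, $R_2$ and two knotted tori from each block.

The two tori from a block have dual product tori in $H_i\times H_j$. These give
classes in $Y$, once their punctures at the summed tori are capped off in the
simply connected pieces. The rim tori have dual classes in the fiber complement
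of $E(2)$, since circles on the fiber bound in both $U_0$ and $U_1$. The
resulting intersection matrix is block triangular and unimodular. Hence
$\mathcal B$ is a basis of $\Lambda$, and $\Lambda$ is a direct summand of
$H_2(X)$ of rank $\ell$. In particular, each of our tori is a primitive class.

Let $K=(2g-2)([\Sigma\times o]+[o\times\Sigma])\in H_2(X)$. Then $K^2>0$ and
$K\cdot\Lambda=0$. So
$$V=\R K\oplus(\Lambda\otimes\R)$$
is a positive semidefinite subspace of dimension $b^+$.

The surface $\Sigma\times\Sigma$ is minimal of general type, and its holomorphic
Euler characteristic $(g-1)^2$ is even. Its invariant is therefore
$\pm(e^K+e^{-K})$ \cite{M}. By Theorem~\ref{glue},
\begin{equation}\label{poly}
\SW_X=\pm(e^K+e^{-K})(e^{T_0}-e^{-T_0})
\prod_{T\text{ summed}}(e^T-e^{-T})
\prod_{T\text{ knotted}}\Delta_{C_T}(e^{2T}).
\end{equation}
All basic classes lie in $V$, and each has Dirac index $k$.

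We now choose the $m_T$ to be distinct primes greater than $4k+3r$, increasing
so rapidly that no two monomials coincide when \eqref{poly} is multiplied out,
$(e^{T_0}-e^{-T_0})^2$ being treated as one factor. This is possible because $K$
and the summed tori are linearly independent, and because the translates of a
finite set by multiples of $2m_TT$ are disjoint once $m_T$ is large. There is
then a spin$^c$ structure $\s_0$ such that
\begin{equation}\label{box}
\SW(\s_0\otimes L)=\pm1\qquad\text{whenever}\qquad
L=\sum_{T\in\mathcal B}n_Tm_TT,\quad 0\leq n_T\leq6 .
\end{equation}

\begin{Prop}\label{sign}
A periodic diffeomorphism $\tau$ of $X$ preserves the orientation. For any
invariant metric, it acts on both $V$ and $H^+$ as multiplication by one and the
same sign.
\end{Prop}

\begin{proof}
The first statement holds because $\sigma(X)\neq0$. By \eqref{poly}, the convex
hull of the basic classes is the Minkowski sum of $[-K,K]$ and segments
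$[-d_TT,d_TT]$. Here $d_T$ is $1$ or $2$ for a summed torus and $6m_T$ for a
knotted torus. No two of these segments are parallel, so up to translation they
are exactly the edges of the polytope, and $\tau$ permutes them. Only $K$ has
nonzero square, and the numbers $6m_T$ are distinct. Hence $\tau$ preserves $K$
and each knotted torus class up to sign, and it permutes the summed classes up
to sign.

The plane of a block is spanned by knotted tori, so it is invariant. It contains
at most one summed class. Thus it contains three invariant lines, and $\tau$
acts on it by a sign. The class $T_*=\sum_{i,j}[a_i\times a_j]$ has a nonzero
component in every block, so all these signs agree. The relation
$R_3=T_0+R_1+R_2$ shows that $R_1$ and $R_2$ are multiplied by the same sign.
Therefore $\tau$ acts on $\Lambda$ by a sign $\varepsilon$, and on $K$ by a sign
$\varepsilon'$.

Since $V\cap H^-=0$, projection is an equivariant isomorphism $V\to H^+$. As
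$\ell$ is even, $\det(\tau|H^+)=\varepsilon'$. On the other hand, \eqref{poly}
has $2g+1$ antisymmetric factors, so $\tau_*\SW_X=\varepsilon\,\SW_X$. By
\eqref{nat}, $\varepsilon=\varepsilon'$.
\end{proof}

\section{Actions Reversing the Basic Classes}

An involution which reverses the basic classes can be combined with charge
conjugation to act on the Seiberg--Witten equations. This idea underlies the
real Seiberg--Witten theory of Tian and Wang \cite{TW}, and Baraglia \cite{Ba}
has related the real and ordinary invariants modulo $2$ by localization. We
prove directly the vanishing statement that we need.

\begin{Prop}\label{minus}
No involution of $X$ acts as $-1$ on $V$.
\end{Prop}

\begin{proof}
Suppose that $\tau$ does, and fix an invariant metric. Then $\tau=-1$ on $H^+$,
and $\tau^*\s_0$ is isomorphic to the conjugate of $\s_0$. So there is an
antilinear isometry $J$ of the spinor bundles $S^\pm$ which covers $\tau$ and is
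compatible with Clifford multiplication. Write $J^2=e^{if}$. Since $J$ commutes
with $J^2$, the function $f+f\circ\tau$ is a constant in $2\pi\Z$. Replacing $J$
with $e^{-if/2}J$, we may assume that $J^2=\pm1$.

Then $J$ acts as an affine involution on spin$^c$ connections, and so fixes one,
say $A$. It acts on imaginary forms by $-\tau^*$. In particular, it fixes
$iH^+$ pointwise. Choose a perturbation $\eta\in iH^+$ for which there are no
reducible solutions. In Coulomb gauge, the perturbed equations are given by a
Fredholm map of Sobolev completions,
$$\mathcal F:i\Omega^1\oplus\Gamma(S^+)\longrightarrow
i\Omega^0_0\oplus i\Omega^+\oplus\Gamma(S^-),$$
$$\mathcal F(a,\phi)=(d^*a,\ F^+_{A+a}-q(\phi)-\eta,\ D_{A+a}\phi),$$
where $\Omega^0_0$ denotes the functions of mean zero. The zero set is compact,
and $\mathcal F$ is equivariant for the compact group generated by $J$ and the
constant gauge transformations $S^1$.

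Choose a finite dimensional invariant subspace $W$ of the target which is
transverse to $\mathcal F$ along the zero set. A small invariant neighborhood
$N$ of the zero set in $\mathcal F^{-1}(W)$ is a manifold of dimension
$\dim W+1$, on which $S^1$ acts freely. The map $\mathcal F$ descends to a
section, with compact zero set, of the bundle
$$E=N\times_{S^1}W\longrightarrow B=N/S^1 .$$
The invariant $\SW(\s_0)$ counts the zeros of a generic compactly supported
perturbation of this section \cite{Br}. Moreover, $J$ induces an involution $j$
of $B$ and of $E$ which preserves the section.

If $[a,\phi]$ is fixed by $j$, then $J\phi=z\phi$ with $|z|=1$, and so
$J^2\phi=\phi$. Thus $B^j$ is empty when $J^2=-1$. When $J^2=1$, we have
$B^j=N^J/\{\pm1\}$, and over $B^j$ the section takes values in the subbundle
$E^j$ with fiber $W^J$. On $J$-invariant elements, the Dirac operator has real
index $k$ and $d^*\oplus d^+$ has index $-b^+$. Hence
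$$\dim B^j-\operatorname{rank}E^j=k-b^+=1-k<0 .$$
A small compactly supported perturbation over $B^j$ therefore removes all zeros
there. We extend it over $B$ and average. The remaining zeros lie where $j$ acts
freely, and there we can achieve transversality equivariantly. The zeros now
come in pairs, so $\SW(\s_0)$ is even. This contradicts \eqref{box}.
\end{proof}

\section{Actions Preserving the Basic Classes}

Throughout this section $p\leq7$, and we suppose that $G\cong\Z/p$ acts
nontrivially on $X$ and trivially on $V$ and $H^+$. The projection of
$\Lambda\otimes\R$ to $H^-$ is injective, and its image is fixed by $G$. So the
invariant lattice $H_2(X)^G$ has corank at most $r$.

Let the fixed set consist of $n$ isolated points and $s$ surfaces. By
Lemma~\ref{lift} the surfaces are orientable, and we write $h_F$ for the genus
of $F$. Choose lifts of the action to $\s_0$ and to the line bundles in
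$\mathcal B$. Tensor products then give lifts to all $L\in\Lambda$, and each
weight becomes a linear form on $\Lambda/p\Lambda$.

\begin{Lem}\label{fixed}
We have $n+2s\leq2\ell+r+3\leq4k+r$, and
$$\sum_F2h_F\leq r,\qquad -\sum_FF^2\leq\frac{(p-2)n+3r}{p+1}.$$
Furthermore, $L\cdot F=0$ for every $L\in\Lambda$ and every fixed surface $F$.
\end{Lem}

\begin{proof}
The Smith inequality and the Lefschetz formula give
$$n+2s+\sum2h_F\leq b_2+2,\qquad n+2s-\sum2h_F\geq b_2+2-2r .$$
Since $b_2=2\ell+r+1$, the first two claims follow.

For $\gamma\neq1$, the $G$-signature theorem \cite{AS} says that
$$\operatorname{Sign}(\gamma)
=-\sum_x\cot\frac{\theta_x}2\cot\frac{\theta'_x}2
+\sum_FF^2\csc^2\frac{\theta_F}2,$$
in terms of the rotation angles of $\gamma$. The left side is at least
$b^+-b^->-r$. Sum over $\gamma$, and use the Cauchy--Schwarz inequality together
with
$$\sum_{i=1}^{p-1}\cot^2\frac{\pi i}p=\frac{(p-1)(p-2)}3,\qquad
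\sum_{i=1}^{p-1}\csc^2\frac{\pi i}p=\frac{p^2-1}3 .$$
This gives the third claim.

By \eqref{adj} the numbers $2h_F-F^2$ are nonnegative, and we have just seen
that their sum is at most $n+2r\leq4k+3r$. For $T\in\mathcal B$, both
$c_1(\s_0)$ and $c_1(\s_0)+2m_TT$ are basic. So \eqref{adj} gives
$m_T|T\cdot F|\leq4k+3r$. By the choice of $m_T$, we have $T\cdot F=0$.
\end{proof}

{\bf The fixed surfaces.}
We bound their contribution for all basic classes at once.

\begin{Lem}\label{surf}
For every equivariant spin$^c$ structure whose first Chern class $c$ is basic,
and every character $\rho:G\to S^1$,
$$\frac1{p-1}\sum_F\sum_{\gamma\neq1}\overline{\rho(\gamma)}\,\nu_F(\gamma)
\leq\frac{p-2}6\,k+2r .$$
\end{Lem}

\begin{proof}
We use Lemmas~\ref{sum} and \ref{fixed}. If $p=2$, then $F$ contributes
$\pm\frac14c\cdot F\leq\frac14(2h_F-F^2)$, and the total is at most $r/2$.

If $p$ is odd, then $t$ is an integer, so $|t|\leq t^2$. By \eqref{adj},
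$$t\,c\cdot F+t^2F^2\leq t^2\bigl(|c\cdot F|+F^2\bigr)\leq\tfrac12(p-1)^2h_F .$$
The quantity to be estimated is therefore at most
$$\frac{p-1}4\sum_Fh_F-\frac{p+1}{24}\sum_FF^2
\leq\frac{(p-2)n}{24}+\frac{pr}8 .$$
Now use $n\leq4k+r$ and $p\leq7$.
\end{proof}

{\bf The isolated fixed points.}
The next lemma uses the fact that $\Lambda$ has nearly half the rank of
$H_2(X)$.

\begin{Lem}\label{cluster}
At most $3r+3$ isolated fixed points $x$ can have the same linear form
$w_x:\Lambda/p\Lambda\to\Fp$.
\end{Lem}

\begin{proof}
Suppose that $u$ points share the form $w$. For this proof only, multiply the
lift to each $L\in\Lambda$ by $\zeta^{-w(L)}$, so that the weights vanish at
these points. Let $\Lambda'\subset\Lambda/p\Lambda$ be the common kernel of the
forms $w_F$. Its dimension is at least $\ell-s$.

Let $L\in\Lambda$ represent an element of $\Lambda'$, and let $L'$ be any
equivariant line bundle. Consider the index of the Dirac operator of $\s_0$,
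twisted by the virtual bundle $(L-1)(L'-1)$. Its dimension is $L\cdot L'$. On
every fixed surface $L$ has degree zero and weight zero, so the surfaces
contribute nothing to its character. Writing $\omega=\zeta(\tau)$, the value of
this character at $\tau$ is
$$\sum_x\omega^{e_x}\,
\frac{(1-\omega^{w_x(L)})(1-\omega^{w_x(L')})}
{(1-\omega^{\alpha_x})(1-\omega^{\beta_x})}.$$
Each summand lies in $\Z[\omega]$. The value of a virtual character is congruent
to its dimension modulo $1-\omega$, and $\Z[\omega]/(1-\omega)=\Fp$. Hence
\begin{equation}\label{loc}
L\cdot L'\equiv\sum_x\frac{w_x(L)\,w_x(L')}{\alpha_x\beta_x}\pmod p .
\end{equation}

Map $\Lambda'$ to $\Fp^{\,n-u}$ by the weights at the remaining points. Since
$\Lambda$ is isotropic, \eqref{loc} shows that the image is totally isotropic
for a nondegenerate bilinear form. So the image has dimension at most $(n-u)/2$.
By \eqref{loc} and Lemma~\ref{lift}, the kernel is orthogonal modulo $p$ to
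$H_2(X)^G$. That lattice is a direct summand of corank at most $r$ in the
unimodular lattice $H_2(X)$, and $\Lambda/p\Lambda$ injects into $H_2(X;\Fp)$.
So the kernel has dimension at most $r$. Thus $\ell-s-r\leq(n-u)/2$, and
Lemma~\ref{fixed} gives $u\leq3r+3$.
\end{proof}

\begin{Prop}\label{plus}
No diffeomorphism of $X$ of prime order $p\leq7$ acts trivially on $V$.
\end{Prop}

\begin{proof}
Let $L$ range over the classes in \eqref{box} with $0\leq n_T\leq p-1$. Since
the $m_T$ are prime to $p$, these represent each element of $\Lambda/p\Lambda$
exactly once. For $\gamma\neq1$, the isolated points contribute
$$P_L(\gamma)=\sum_x\nu_x(\gamma)\,\zeta(\gamma)^{w_x(L)}$$
to $\chi_{\s_0\otimes L}(\gamma)$, where $\nu_x$ is computed for $\s_0$. We have
$|\nu_x(\gamma)|\leq\frac14\csc^2\frac\pi7<2$. By the orthogonality of the
characters of $\Lambda/p\Lambda$ and by Lemma~\ref{cluster}, the mean of
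$|P_L(\gamma)|^2$ over $L$ is
$$\sum_{w_x=w_y}\nu_x(\gamma)\,\overline{\nu_y(\gamma)}\leq4n(3r+3).$$
We may therefore choose $L$ so that
\begin{equation}\label{small}
\frac1{p-1}\sum_{\gamma\neq1}|P_L(\gamma)|\leq2\sqrt{(4k+r)(3r+3)} .
\end{equation}

Put $\s=\s_0\otimes L$. Since $\SW(\s)=\pm1$, Theorem~\ref{fang} provides a
character $\rho$ of multiplicity at least $k$ in $\chi_\s$. As $\chi_\s(1)=k$,
this means that
$$k\leq\frac1{p-1}\sum_{\gamma\neq1}\overline{\rho(\gamma)}\,\chi_\s(\gamma).$$
Combining this with \eqref{index}, \eqref{small} and Lemma~\ref{surf}, we find
$$k\leq\tfrac56k+2r+2\sqrt{(4k+r)(3r+3)} .$$
But $k>g^2$, while $r\leq17g$, $4k+r\leq5g^2$ and $3r+3\leq49g$. It follows that
$g^2/6<34g+32g^{3/2}$, which is false for $g>10^5$.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
By Propositions~\ref{sign}, \ref{minus} and \ref{plus}, the manifold $X$ has no
diffeomorphism of order $2$, $3$, $5$ or $7$. By Proposition~\ref{top} it is
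simply connected and symplectic. Its signature is $8$ modulo $16$, so its
intersection form is odd by Rokhlin's theorem. Freedman's theorem \cite{Fr} then
gives the stated homeomorphism type. An exceptional sphere would produce two
basic classes whose difference has negative square. This cannot happen in $V$,
so $X$ is minimal. Finally, the lattice lengths of the edges of the polytope of
basic classes are diffeomorphism invariants, and they include the numbers
$12m_T$. Letting the primes $m_T$ grow gives infinitely many diffeomorphism
types.
\end{proof}

\section{Larger Primes}

The restriction to $p\leq7$ is essential only in Lemma~\ref{surf}, where we need
$(p-2)/6<1$. For $p\geq11$, our estimates allow a fixed sphere whose
self-intersection is negative and comparable in size to $b_2(X)$. Its term in
\eqref{index} could by itself supply the multiplicity that Theorem~\ref{fang}
requires. We do not know whether $X$ contains such a sphere, nor whether it has
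a nontrivial periodic diffeomorphism of any order.

\begin{Rem}
The difficulty disappears when there are no fixed surfaces. Given $N\geq3$,
replace the $(2,7)$ torus knot with the $(2,2N+1)$ torus knot. For $p\leq N$,
the proof of Proposition~\ref{plus} then bounds $k$ by a constant, depending
only on $N$, times $g^{3/2}$. So for large $g$ the resulting manifolds also have
no diffeomorphism of prime order at most $N$ with finite fixed set.
\end{Rem}

\end{document}
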